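\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\bT}{\mathbf T}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\hf}{\tfrac12}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{abstract}
We prove that the extended Q-system describes the full spectrum of rational $\so(2r)$ spin chains, and of all chains of simply laced type. For any tensor product of fundamental representations of the Yangian, any inhomogeneities and any diagonal twist, including the periodic case, the joint eigenvalues of the transfer matrices are in bijection with the polynomial solutions of the Q-system modulo symmetry. If the tensor product is cyclic, each eigenspace is a single multiplet. If it is irreducible, the algebra of transfer matrices is the coordinate ring of the scheme of solutions. In particular, the homogeneous periodic $\so(2r)$ chain in the vector representation has simple spectrum on highest weight vectors. We also show that Frassek's oscillator traces are the Q-operators of the extremal nodes, which proves his QQ-relations for every rank and length.
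\end{abstract}

\title[Completeness of the operatorial Q-system]{Completeness of the operatorial Q-system of orthogonal and other simply laced spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Rational spin chains with orthogonal symmetry go back to the R-matrix of \cite{ZZ} and the Bethe ansatz of \cite{Re,dVK}. Their Q-operators came much later. Frassek \cite{Fr} found oscillator Lax matrices for the three extremal nodes of $D_r$, proposed that their traces are Q-operators, and tested three QQ-relations for $r=4$ and length $N\le3$. Functional relations for all nodes were then developed in \cite{FFK,ESV}, and formulas expressing transfer matrices through the oscillator traces were proved in \cite{FKT}. For quantum affine algebras, TQ-relations and polynomiality were proved in \cite{FH1}. The extended QQ-system was formulated in Grothendieck rings in \cite{FH2}; see \cite{KLLPW,GHL} for recent results on it.

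Such relations are necessary conditions on the spectrum. They do not say whether every polynomial solution belongs to a state, or whether it can belong to several. In type $A$ these questions were settled for chains of vector representations in \cite{MTV1,MTV2,CLV}, and for Gaudin models in \cite{FFR,Ry2}. For $\so(2r)$, Ekhammar and Volin \cite{EV} conjectured that the number of polynomial solutions is the number of multiplets (\emph{completeness}) and that their coordinate ring is the Bethe algebra (\emph{faithfulness}). They noted that completeness was not known even in general position.

Here we prove both properties for the full extended Q-system of \cite{ESV}, in types $A$, $D$ and $E$, for every irreducible tensor product of fundamental representations and every diagonal twist. The bijection between solutions and eigenvalues holds without irreducibility. The precise statements are Theorems~\ref{thm:1} and~\ref{thm:2}. There are two main steps. First, after adding sites near infinity, singular solutions are approximated by Bethe roots in general position, and these form an irreducible variety. Second, the Gaudin algebra is shown to have only one eigenvector in each multiplicity space of a level one module.

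Section~\ref{sec:R} fixes conventions, and Section~\ref{sec:Qsys} introduces Q-systems and states the results. Section~\ref{sec:reg} constructs Q-operators for regular twists. Section~\ref{sec:compl} shows that every solution is an eigenvalue, and Section~\ref{sec:any} treats arbitrary twists. The proofs are completed in Section~\ref{sec:nondeg}. In Section~\ref{sec:osc} we return to the oscillator construction, and Section~\ref{sec:conc} lists what remains open.

\section{R-matrices and transfer matrices}\label{sec:R}

Let $\g$ be simple and simply laced of rank $r$, with roots of squared length $2$, Coxeter number $h$ and Weyl group $W$. We use the usual symbols $\alpha_i,\omega_i,e_i,f_i,\rho$. We write $i\sim j$ for adjacent nodes and fix $\pi_i\in\{0,1\}$ with $\pi_i\ne\pi_j$ for $i\sim j$. Let $G$ be the simply connected group, with Borel subgroups $B_\pm=\TT N_\pm$, and let $\dot w$ represent $w\in W$. The irreducible $G$-module of highest weight $\omega_i$ is $L_i$, with highest vector $v_i$. For functions we abbreviate $F^\pm(u)=F(u\pm\hf)$.

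\subsection{Transfer matrices}
We follow \cite{GTLW} with $\hbar=1$. The universal R-matrix of the Yangian $Y(\g)$ is $R(u)=1+\Omega/u+\cdots$. An irreducible module with Drinfeld polynomials $P_i$ has highest weight $\xi_i(u)=P_i(u+1)/P_i(u)$. Its highest monomial is the product of the $Y_{i,a}$ over the roots $a$ of the $P_i$. The fundamental module $V_i(a)$ has highest monomial $Y_{i,a}$, and $V_i=V_i(0)$.

On irreducible modules $U,V$, the R-matrix normalised to fix the product of highest vectors is a rational function $\bar R_{U,V}(u)$ with $\bar R_{U,V}(\infty)=1$. The diagonal entries of $\bar R_{V_i,V_j}(u)$ at $f_iv_i\otimes v_j$ and at $v_i\otimes f_jv_j$ both equal
\begin{equation}\label{eq:sl2}
 \big(u/(u+1)\big)^{\delta_{ij}} .
\end{equation}
For $i\neq j$ this follows from $\g$-invariance, and for $i=j$ it is the $\mathfrak{sl}(2)$ computation.

The quantum space and its data are
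\[
 H=V_{i_1}(\theta_1)\otimes\cdots\otimes V_{i_N}(\theta_N),\qquad
 P_i(u)=\prod_{n:\,i_n=i}(u-\theta_n),\qquad \lambda=\sum_i\lambda_i\omega_i,
\]
where $\lambda_i=\deg P_i$. Throughout, a weight $\mu$ and integers $M_i$ are related by $\mu=\lambda-\sum_iM_i\alpha_i$. We call $H$ \emph{cyclic} if its highest vector generates it. This can always be arranged by reordering the sites \cite{TG,Tan}.

For a twist $t\in\TT$ and irreducible $U$ put
\[
 \bT_U(u)=\tr_U\, t\,\bar R_{U,V_{i_N}}(u-\theta_N)\cdots\bar R_{U,V_{i_1}}(u-\theta_1),\qquad \bT_i=\bT_{V_i}.
\]
The same trace of the universal R-matrix is $\eta_U(u)\bT_U(u)$, and defines a homomorphism on the Grothendieck ring. The scalar $\eta_U$ is obtained from the highest monomial by a substitution $Y_{i,a}\mapsto\eta_i(u+a)$, with $\eta_i=1+(\omega_i,\lambda)/u+\cdots$.

The coefficients of the universal traces generate the commutative Bethe algebra $\cB(t)\subset Y(\g)$. It commutes with the centraliser $G^t$, a connected reductive group with Lie algebra $\fl$. The twist is \emph{regular} if $G^t=\TT$, and the periodic chain has $G^t=G$. Let $H_\mu^\sing\subset H_\mu$ be the space of $\fl$-highest vectors of weight $\mu$, and $\cB_\mu$ the image of $\cB(t)$ in its endomorphisms.

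\subsection{Characters}
Put $A_{i,a}=Y_{i,a-1/2}Y_{i,a+1/2}\prod_{j\sim i}Y_{j,a}^{-1}$. We need four facts on the $q$-character $\chi$. They pass from quantum loop algebras to Yangians by \cite{GTL}.

\begin{itemize}
\item[(C1)] The Grothendieck ring is the polynomial ring in the $V_i(a)$, and $\chi$ is an injective ring homomorphism. An irreducible character is its highest monomial times a polynomial in the $A_{j,a}^{-1}$ with constant term $1$. For $V_i$ the linear part of this polynomial is $A_{i,1/2}^{-1}$, and only $Y_{j,b}$ with $b\in\frac{\pi_i-\pi_j}2+\Z$ occur \cite{FR,FM}.
\item[(C2)] The image of $\chi$ is the joint kernel of the $r$ screening derivations $Y_{j,a}\mapsto\delta_{ij}Y_{i,a}S_{i,a}$, where $S_{i,a+1/2}=A_{i,a}S_{i,a-1/2}$ \cite{FM}.
\item[(C3)] Let $W_k$ be the irreducible module with highest monomial $Y_{i,0}Y_{i,-1}\cdots Y_{i,1-k}$. Its polynomial in the $A^{-1}_{j,a}$ stabilises in each degree as $k\to\infty$. Every non-highest monomial contains a negative power of some $Y_{j,b}$ with $b\in\hf\Z$ and $0\le b\le h/2$ \cite{N2,He}.
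\item[(C4)] Every dominant monomial obtained from the highest monomial of $H$ by multiplying with factors $A^{-1}_{j,a}$ is the highest monomial of a composition factor of $H$.
\end{itemize}
The last fact is deduced from \cite{N1} in Appendix~\ref{app}. A nontrivial product of $A^{-1}_{j,a}$, with all $a$ in one class modulo $\hf\Z$, has negative exponents at both of its ends. Hence $H$ is irreducible if no difference $\theta_n-\theta_m$ lies in $\hf\Z\setminus\{0\}$. This includes the homogeneous chain.

\section{Polynomial Q-systems}\label{sec:Qsys}

\subsection{Definition and results}
To keep track of multiplicities we allow coefficients in a finite-dimensional local commutative $\C$-algebra $K$. Reduction always means reduction modulo its maximal ideal. Let $\iota_i:\bigotimes_{j\sim i}L_j\to\Lambda^2L_i$ be the $G$-map that factors through the highest component and sends $\bigotimes v_j$ to $v_i\wedge f_iv_i$.

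A \emph{polynomial Q-system} over $K$ is a family $\Psi_i\in L_i\otimes K[u]$ such that
\begin{gather}
 \Psi_i(u+\tfrac{\pi_i}2)=g(u)v_i\quad\text{for some } g(u)\in G(K\otimes\C(u)),\label{eq:Q1}\\
 t^{\pi_i}\Psi_i^-\wedge t^{\pi_i-1}\Psi_i^+=P_i\;\iota_i\Big(\bigotimes_{j\sim i}\Psi_j\Big).\label{eq:Q2}
\end{gather}
This is the extended Q-system of \cite{ESV} with twist and sources written out. Over $\C$, condition \eqref{eq:Q1} says that the vectors are not identically zero and obey the Pl\"ucker relations. The group $G^t$ acts on the solutions.

Let $Q_i$ be the \emph{top component} of $\Psi_i$, that is, the coefficient of $v_i$. The \emph{weight} of $\Psi$ is $\lambda-\sum_i(\deg Q_i)\alpha_i$. The family $\dot w^{-1}\Psi$ is a Q-system with twist $w^{-1}t$, and we denote its top components by $Q_{w\omega_i}$. For $\gamma=w\omega_i$ and $\gamma'=ws_i\omega_i$, equation \eqref{eq:Q2} contains the QQ-relation
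\begin{equation}\label{eq:QQ}
 t^{\gamma}Q_\gamma^-Q_{\gamma'}^+-t^{\gamma'}Q_\gamma^+Q_{\gamma'}^-=c\,P_i\prod_{j\sim i}Q_{w\omega_j},\qquad c\in\C^\times .
\end{equation}
By \eqref{eq:Q1} there is a $w$ for which all $Q_{w\omega_i}$ have nonzero reduction. By \eqref{eq:QQ} this then holds for every $w$.

Write $\chi(V_i)$ as in (C1). Define the rational function $T_i(u)$ by substituting $Y_{i,0}\mapsto t^{\omega_i}Q_i^-/Q_i^+$ in the prefactor and $A_{j,a}^{-1}\mapsto\mathsf a_j(u+a)$, where
\begin{equation}\label{eq:TQ}
 \mathsf a_j(u)=t^{-\alpha_j}\,\frac{P_j^-}{P_j^+}\,\frac{Q_j(u+1)}{Q_j(u-1)}\prod_{k\sim j}\frac{Q_k^-}{Q_k^+}.
\end{equation}
We call this the \emph{TQ-formula}.

\begin{thm}\label{thm:1}
Let the twist $t\in\TT$ and the inhomogeneities be arbitrary.
\begin{itemize}
\item[(a)] The TQ-formula is a bijection from the $G^t$-orbits of complex polynomial Q-systems onto the joint eigenvalues of the $\bT_i(u)$ on $H$. Every orbit contains systems of $\fl$-dominant weight. These have a common weight $\mu$ and, up to constants, common $Q_i$. The eigenvalue occurs only in $\fl$-multiplets of highest weight $\mu$.
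\item[(b)] If $H$ is cyclic, every joint eigenspace in $H_\mu^\sing$ is a line. The algebra $\cB_\mu$ is maximal commutative and has dimension $\dim H_\mu^\sing$.
\item[(c)] Suppose that all $\omega_{i_n}$ are minuscule, all $\theta_n$ have the same real part, and $t$ is unitary. Then $\cB_\mu$ is diagonalisable with simple spectrum, and exactly $\dim H^\sing_\mu$ distinct orbits have dominant weight $\mu$.
\end{itemize}
\end{thm}

For $\so(2r)$, part (c) covers all chains of vectors and spinors.

\begin{thm}\label{thm:2}
Let $t\in\TT$, and let $\mu$ be $\fl$-dominant with all $M_i\ge0$. There are monic polynomials $\bQ_i\in\cB_\mu[u]$ of degree $M_i$ whose coefficients generate $\cB_\mu$ and which give the $\bT_i$ through the TQ-formula. For every homomorphism $\psi:\cB_\mu\to K$, the $\psi(\bQ_i)$ are the top components of a polynomial Q-system over $K$.

If $H$ is irreducible, every tuple of monic polynomials of degrees $M_i$ that extends to a polynomial Q-system over $K$ arises from exactly one $\psi$. Thus $\cB_\mu$ is the coordinate ring of the scheme of such tuples, and their number with multiplicity is $\dim H_\mu^\sing$.
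\end{thm}

\subsection{Bands}
On a lattice of spectral parameters the twist and the sources can be removed. The resulting objects are a form of the bands of Francone and Leclerc, and Lemma~\ref{lem:band} is a version of their results \cite{FL1,FL2}. We prove it in our conventions.

Let $\Gamma=\{(i,a):a\in\frac{\pi_i}2+\Z\}$. A \emph{band} over a commutative $\C$-algebra $K$ is a family $q_{i,a}\in L_i\otimes K$, $(i,a)\in\Gamma$, with $q_{i,\pi_i/2}=gv_i$ for some $g\in G(K)$ and
\[
 q_{i,a-1/2}\wedge q_{i,a+1/2}=\iota_i\Big(\bigotimes_{j\sim i}q_{j,a}\Big).
\]
It is \emph{normalised} if $q_{i,\pi_i/2}=v_i$ and the $q_{i,a}$ with $2a\in\{h,h+1\}$ are lowest weight vectors. Let $x_{i,a}$ be the top components. If they are invertible, put $Y_{i,a}=x_{i,a-1/2}/x_{i,a+1/2}$, and let $F_{i,a}$ be the value of $\chi(V_i(a))$, for $(i,a+\hf)\in\Gamma$.

\begin{lem}\label{lem:band}
\begin{itemize}
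\item[(a)] Any invertible $x_{i,a}$ are the top components of a band, unique up to $N_-(K)$.
\item[(b)] $G(K)$ acts freely on bands, and each orbit contains one normalised band.
\item[(c)] The $F_{i,a}$ are $G$-invariant. The components of the normalised band are universal polynomials in them.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that the vectors at positions $a$ and $a+\hf$ are the $gv_i$. The band relation says exactly that $q_{i,a+1}=g(f_iv_i+\tau_iv_i)$ for some $\tau_i\in K$. So a step to the right replaces $g$ by $g\prod_i\exp(\tau_ie_i)\dot s_i$, with the product over nodes of one parity and $\dot s_iv_i=f_iv_i$. Steps to the left are similar. In particular, bands on a finite window form a smooth irreducible variety.

If the top components are invertible, we may take $g\in B_-$. Then $\tau_i=x_{i,a+1}/x_{i,a}$, and the next $g$ may be taken to be $g\prod_i\exp(f_i/\tau_i)\tau_i^{\alpha_i^\vee}\in B_-$. This proves (a). The reflections in $h$ consecutive steps form a reduced word for $w_0$, so these steps multiply $g$ by an element of $N_+\dot w_0$. This proves (b).

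Functions of the $Y_{j,a}$ are $B_-$-invariant. The generator $e_i$ changes only the $x_{i,a}$, by the coefficient of $f_iv_i$ in $q_{i,a}$. By the band relation it changes $\log Y_{i,a}$ by
\[
 S_{i,a}=-\frac{\prod_{j\sim i}x_{j,a}}{x_{i,a-1/2}\,x_{i,a+1/2}},\qquad\text{and}\qquad S_{i,a+1/2}=A_{i,a}S_{i,a-1/2}.
\]
By (C1) and (C2), the $G$-invariant Laurent polynomials in the $Y_{j,a}$ are therefore exactly the polynomials in the $F_{i,a}$. The components of the normalised band are $G$-invariant. They are Laurent polynomials in the $x_{i,a}$ by (a) and (b), hence in the $Y_{i,a}$ by $\TT$-invariance.
\end{proof}

Given a Q-system, choose $u_0$ such that the $P_i$ and $Q_i$ are invertible on $u_0+\hf\Z$. Define $\sigma_{i,a}$ by $\sigma_{i,\pi_i/2}=1$ and $\sigma_{i,a-1/2}\,\sigma_{i,a+1/2}\,P_i(u_0+a)=\prod_{j\sim i}\sigma_{j,a}$. We obtain a band with
\begin{equation}\label{eq:restrict}
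 q_{i,a}=\sigma_{i,a}\,t^{-\lfloor a\rfloor}\Psi_i(u_0+a),\qquad
 F_{i,a}=\frac{\sigma_{i,a-1/2}}{\sigma_{i,a+1/2}}\,T_i(u_0+a).
\end{equation}
Hence the $T_i$ are unchanged by $G^t$ and by $(\Psi,t)\mapsto(\dot w^{-1}\Psi,w^{-1}t)$.

We can also write $\Psi_i(u_i)=b(u)v_i$, with $u_i=u+\frac{\pi_i}2$ and $b(u)\in B_-$. As in the proof above, \eqref{eq:Q2} is then equivalent to
\begin{equation}\label{eq:miura}
 b(u+1)=t\,b(u)\,m(u),\qquad m(u)=\prod_i\exp\Big(\frac{P_i(u_i+\frac12)}{\tau_i}f_i\Big)\tau_i^{\alpha_i^\vee}.
\end{equation}
Here $\tau_i=t^{-\omega_i}Q_i(u_i+1)/Q_i(u_i)$, and the factors with $\pi_i=0$ stand on the left.

\section{Q-operators for regular twist}\label{sec:reg}

In this section we obtain Q-operators for all nodes from the modules $W_k$ with $k\to\infty$. The use of this limit comes from \cite{HJ,FH1}.

\begin{prop}\label{prop:reg}
Let $t$ be regular. For every $\gamma\in W\omega_i$ there is a monic polynomial operator $\bQ_\gamma(u)$ on $H_\mu$, of degree $(\lambda,\omega_i)-(\mu,\gamma)$, with coefficients in the image of $\cB(t)$. These operators satisfy \eqref{eq:QQ} with $c=t^\gamma-t^{\gamma'}$, and the $\bQ_i=\bQ_{\omega_i}$ give the $\bT_i$ through the TQ-formula. Each joint eigenvalue of the $\bQ_i$ extends to a polynomial Q-system whose degree is bounded in terms of $\lambda$.
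\end{prop}

\subsection{Polynomiality}\label{sec:poly}
Put $z_j=t^{-\alpha_j}$. On $H_\mu$ there are unique series $\Lambda_j=t^{\omega_j}(1+O(1/u))$ over the Bethe algebra such that
\begin{equation}\label{eq:formal}
 \eta_U(u)\bT_U(u)=\chi(U)\big|_{Y_{j,a}=\Lambda_j(u+a)}
\end{equation}
for $U=V_1,\dots,V_r$. Indeed, at each order in $1/u$ the new coefficients enter through the matrix $t^{-\omega_i}\tr_{V_i}(t\alpha_j^\vee)$, whose determinant is $\prod_{\alpha>0}(1-t^{-\alpha})$. By (C1), equation \eqref{eq:formal} then holds for all $U$.

The term $\Omega/u$ gives $\Lambda_i=t^{\omega_i}(1+(\omega_i,\mu)/u+\cdots)$. So there is a unique series $\bQ_i=u^{M_i}(1+O(1/u))$ with
\[
 \Lambda_i=t^{\omega_i}\eta_i\,\bQ_i^-/\bQ_i^+ .
\]
Its coefficients are polynomial in $\theta$ and rational in $z$. They have no poles at regular twists or at $z=0$.

We claim that the $\bT_{W_k}$ have a common denominator. At a pole $u_*$ of $\bar R_{W_k,V_j}$, the leading coefficient gives a nonzero intertwiner $W_k(u_*)\otimes V_j\to V_j\otimes W_k(u_*)$ whose image misses the highest weight. Take the highest vector of an irreducible submodule of the image, and consider its component of maximal weight in the factor $V_j$. By triangularity of the coproduct, this component lies on the highest vector of $V_j$. The highest monomial of the submodule is thus $Y_{j,0}$ times a non-highest monomial of $W_k(u_*)$. It is dominant, so (C3) gives $u_*\in\hf\Z\cap[-h/2,0]$.

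For $k>h$, the module $W_k$ is a subquotient of $W_h\otimes W_{k-h}(-h)$, and the R-matrix of the second factor is regular on this interval. So the pole orders are bounded by those for $W_h$. Hence there is a monic $D(u)$ such that $D\bT_{W_k}$ is a polynomial for all $k$.

Now work modulo the $n$th power of the ideal $(z_1,\dots,z_r)$. By (C3) and \eqref{eq:formal}, for all large $k$,
\begin{equation}\label{eq:KR}
 t^{-k\omega_i}\bT_{W_k}(u)\equiv\mathbf F(u)\,\bQ_i(u-k+\hf).
\end{equation}
Here $\mathbf F$ is independent of $k$ and equals $u^{-M_i}$ times an invertible series in $1/u$. Multiply by $D(u)$. The coefficients of negative powers of $u$ on the right are polynomials in $k$ that vanish for large integers $k$, hence identically. Differentiating $p$ times in $k$ shows that $D(u)\mathbf F(u)\bQ_i^{(p)}(u+\hf)$ is a polynomial. It is $O(u^{\deg D-p})$, so $\bQ_i^{(p)}\equiv0$ for $p>\deg D$. Since $n$ is arbitrary, $\bQ_i$ is a polynomial.

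On the highest vector of $H$ we thus have $\bQ_i=1$. There, by \eqref{eq:sl2}, the coefficient of $z_i$ in $t^{-\omega_i}\bT_i$ is $P_i(u)/P_i(u+1)$. Comparison with \eqref{eq:formal} gives
\begin{equation}\label{eq:eta}
 \eta_i^-\eta_i^+\prod_{j\sim i}\eta_j^{-1}=P_i^+/P_i^- .
\end{equation}
So \eqref{eq:formal} is the TQ-formula. As the Cartan matrix is invertible, \eqref{eq:eta} determines the series $\eta_i$.

\subsection{QQ-relations}
Let $K$ be a local factor of the Bethe algebra on $H_\mu$, and put $Q_i=\bQ_i$. Equation \eqref{eq:miura} has a solution $b\in B_-(K((1/u)))$ with torus part $\prod_iQ_i(u_i)^{\alpha_i^\vee}$. To see this, proceed by height: each root coordinate obeys an equation $y(u+1)-t^{-\alpha}y(u)=(\text{known})$, and $t^\alpha\ne1$.

We obtain a Q-system with coefficients in $K((1/u))$. By induction from \eqref{eq:QQ}, all its $Q_\gamma$ have invertible leading coefficients. By Lemma~\ref{lem:band}(c), the series $t^{w\omega_i}\eta_iQ^-_{w\omega_i}/Q^+_{w\omega_i}$ also solve \eqref{eq:formal}. The transfer matrices for $t$ and $w^{-1}t$ are conjugate under $\dot w$. By uniqueness, $Q_{w\omega_i}$ is therefore proportional to the polynomial
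\begin{equation}\label{eq:weyl}
 \bQ_{w\omega_i}:=\dot w\,\big(\bQ_i|_{t\to w^{-1}t}\big)\,\dot w^{-1}.
\end{equation}
This proves \eqref{eq:QQ} for the operators, and the leading coefficients fix $c$.

Now reduce to $K=\C$. The extremal coordinates have no common zero on the closed orbit in $\mathbb P(L_i)$, since such a zero set would contain a $\TT$-fixed point. So each component of $\Psi_i$ satisfies a monic homogeneous equation over the polynomials $Q_\gamma$, $\gamma\in W\omega_i$. It is integral over $\C[u]$ and has degree at most $\max_\gamma\deg Q_\gamma$.

By \eqref{eq:miura}, the finite extension of $\C(u)$ generated by the entries of $b$ is stable under $u\mapsto u+1$. Its finite branch points form a finite set invariant under this shift, so there are none, and the extension is trivial. The components are thus rational and integral, hence polynomial. This proves Proposition~\ref{prop:reg}.

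\section{From Q-systems to eigenvalues}\label{sec:compl}

From now on the twist is arbitrary. Evaluating \eqref{eq:QQ} at $u\pm\hf$ modulo $Q_i(u)$ gives the Bethe equations
\begin{equation}\label{eq:bethe}
 Q_i\ \Big|\ t^{\alpha_i}P_i^+\,Q_i(u-1)\prod_{j\sim i}Q_j^+\;+\;P_i^-\,Q_i(u+1)\prod_{j\sim i}Q_j^- .
\end{equation}

\subsection{Bethe roots in general position}
Call a chain \emph{long} for the degrees $M_i$ if $\lambda_i\ge2M_i$ for all $i$. For such degrees let $\cN$ be the scheme of triples $(t,P,Q)$ with the following properties: $t\in\TT$; the $P_i,Q_i$ are monic of degrees $\lambda_i,M_i$; equation \eqref{eq:bethe} holds; and
\begin{equation}\label{eq:coprime}
 Q_i(u)\text{ is coprime to }Q_i(u+1)\text{ and to }Q_j^+\text{ for }j\sim i.
\end{equation}

\begin{lem}\label{lem:N}
$\cN$ is smooth and irreducible of dimension $r+N$, and its slices at fixed $t$ are smooth. Each of its points gives a joint eigenvalue on $H_\mu$ through the TQ-formula.
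\end{lem}

\begin{proof}
Fix $t$ and $Q$ satisfying \eqref{eq:coprime}. The residues of $P_i^+$ and $P_i^-$ modulo $Q_i$ can be prescribed independently. So \eqref{eq:bethe} imposes $M_i$ independent affine conditions on $P_i$, and $\cN$ is an affine bundle over an open set of pairs $(t,Q)$. This proves the first assertion.

At $z=0$, the operator $\bQ_i^-/\bQ_i^+$ is the entry of the monodromy between highest vectors of $V_i$. This entry can only raise the total weight of the first $n$ sites, for each $n$. It is therefore block triangular, and its diagonal blocks are products of one-site entries. For each $j$, put $M_j$ sites of type $j$ in the state $f_jv_j$, and put all other sites in their highest state. By \eqref{eq:sl2} this block gives the eigenvalue $Q_j=\prod(u-\theta_n+\hf)$, with the product over the chosen sites of type $j$. It satisfies \eqref{eq:coprime} for generic $\theta$.

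By continuity and Proposition~\ref{prop:reg}, some point of $\cN$ is an eigenvalue for every $(t,P)$ in a nonempty open set. The points of $\cN$ that are eigenvalues thus form a Zariski closed subset of dimension at least $r+N$, which must be $\cN$.
\end{proof}

\subsection{Singular solutions}
Call a Q-system \emph{primitive} if the reductions of the vectors $\Psi_i(u)$ vanish nowhere on $\C$. For a general complex system, let $D_i$ be the monic greatest common divisor of the components of $\Psi_i$. Then $\Psi_i^\circ=\Psi_i/D_i$ is a primitive system with sources
\begin{equation}\label{eq:red}
 P_i^\circ=P_i\prod_{j\sim i}D_j\big/(D_i^-D_i^+).
\end{equation}
These are polynomials: at each $u$ the nonzero vectors $\Psi_j^\circ(u)$, $j\sim i$, belong to a common flag, so $\iota_i(\bigotimes\Psi_j^\circ)$ vanishes nowhere. The monomial of $P^\circ$ is that of $P$ times the factors $A_{i,a}^{-1}$, for $a$ running over the roots of the $D_i$. By (C4), all Q-systems are primitive when $H$ is irreducible.

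The next proof moves a solution by a generic group element, as in the populations of Mukhin and Varchenko \cite{MV}, and absorbs the unwanted zeros into the sources.

\begin{lem}\label{lem:approx}
Let $\Psi$ be a primitive system over $K$ with monic $Q_i$ of degrees $M_i$. Form $\cN$ with source degrees $\max(\lambda_i,2M_i)$. There is a sequence of $K$-points $(t,P',Q')$ of $\cN$ such that $Q_i'\to Q_i$ and, after rescaling by invertible constants, $P_i'\to P_i$ coefficientwise.
\end{lem}

\begin{proof}
Choose a logarithm of $t$ and put $\Phi_i(u)=t^{-u+\pi_i/2}\Psi_i(u)$. These entire functions satisfy \eqref{eq:Q2} without twist, and so do the $g\Phi_i$ for $g\in G$. Let $Q_i^g$ be $t^{(u-\pi_i/2)\omega_i}$ times the top component of $g\Phi_i$. The $Q_i^g$ satisfy \eqref{eq:bethe} as entire functions, and $Q_i^g\to Q_i$ locally uniformly as $g\to1$.

For almost all $g$, their reductions have no common zeros of the kind excluded in \eqref{eq:coprime}. Indeed, for fixed $u$, primitivity shows that $g\mapsto Q_i^g(u)$ is a nonzero multiple of a translate of the $i$th principal minor, an irreducible function on $G$. The functions $Q_i^g(u)$ and $Q_j^g(u+\hf)$ have different weights under left multiplication by $\TT$. The functions $Q_i^g(u)$ and $Q_i^g(u+1)$ are not proportional unless $P_i(u+\hf)=0$, by \eqref{eq:Q2}. So the bad $g$ have codimension at least two for all but finitely many $u$, and at least one for these. The bad pairs $(u,g)$ form an analytic set of dimension less than $\dim G$, whose image in $G$ has measure zero.

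Let $g\to1$ through good elements. On a fixed large disc, Weierstrass preparation gives $Q_i^g=Q_i'E_i$, with $Q_i'$ monic of degree $M_i$, $Q_i'\to Q_i$ and $E_i\to1$. On a slightly smaller disc, $Q'$ satisfies \eqref{eq:bethe} with the holomorphic sources
\[
 \tilde P_i=P_i\prod_{j\sim i}E_j\big/(E_i^-E_i^+).
\]
Only their residues modulo $(Q_i')^-(Q_i')^+$ matter. Let $P_i'$ be $P_i$ plus the remainder of $\tilde P_i-P_i$ modulo this polynomial. The remainder has degree less than $2M_i$ and tends to zero. If $\lambda_i<2M_i$, add also a nonzero multiple of $(Q_i')^-(Q_i')^+$ tending to zero.
\end{proof}

\begin{prop}\label{prop:compl}
A complex polynomial Q-system of weight $\mu$ gives a joint eigenvalue on $H_\nu$ for some $\nu\ge\mu$.
\end{prop}

\begin{proof}
For a primitive system apply Lemmas~\ref{lem:approx} and~\ref{lem:N}. Among the roots of the $P_i'$, there are $N$ that tend to the $\theta_n$, and the others tend to infinity. Since $\bar R(\infty)=1$, the transfer matrices of the long chain $H\otimes H'$ tend to $\bT_i\otimes1$. A limit of unit eigenvectors is an eigenvector whose weight lies $\sum M_i\alpha_i$ below the highest one. Its components in $H$ have weights $\nu\ge\mu$.

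In general, passing to $\Psi^\circ$ leaves the $\mathsf a_j$ unchanged, and $\eta_i^\circ=\eta_iD_i^-/D_i^+$ by \eqref{eq:eta}. So $\eta_iT_i=\eta_i^\circ T_i^\circ$. This is an eigenvalue of the universal transfer matrices on a composition factor of the chain with sources \eqref{eq:red}. By (C4) that factor occurs in $H$. Finally, $\Psi$ and $\Psi^\circ$ have the same weight.
\end{proof}

\section{Q-operators for arbitrary twist}\label{sec:any}

\subsection{From eigenvalues to Q-systems}

\begin{lem}\label{lem:ext}
Let $\psi$ be a homomorphism from the Bethe algebra on $H_\mu$ to $K$. If polynomials $Q_i\in K[u]$ with nonzero reductions give the $\psi(\bT_i)$ through the TQ-formula, they are the top components of a polynomial Q-system. Two complex polynomial Q-systems with the same $T_i$ are related by $G^t$.
\end{lem}

\begin{proof}
\emph{Step 1.} We show that the Bethe algebra of a long chain is diagonalisable on $H_\mu$ for generic $(t,\theta)$. For generic $\theta$ all systems are primitive. By Proposition~\ref{prop:reg} and Lemma~\ref{lem:approx}, the eigenvalues of the $\bQ_i$ then lie in the closure of $\cN$. The boundary of $\cN$ has dimension less than $r+N$, so for generic $(t,P)$ they lie in $\cN$. The $\bQ_i$ satisfy \eqref{eq:bethe} as operators. They therefore generate a quotient of the coordinate ring of a generic fibre of $\cN$, which is finite and reduced.

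\emph{Step 2.} In the polynomials of Lemma~\ref{lem:band}(c), substitute for $F_{j,a}$ the expression in \eqref{eq:restrict} with $\bT_j$ in place of $T_j$. Divide the resulting vector at $(i,n+\frac{\pi_i}2)$ by $\sigma_{i,n+\pi_i/2}$ and call it $\mathbf y_i(n)$. Let $\mathsf S$ be the shift $n\mapsto n+1$. We claim that on $H_\mu$, for some $d$,
\begin{equation}\label{eq:rec}
 \prod_{\gamma\text{ weight of }L_i}(\mathsf S-t^{-\gamma})^d\,\mathbf y_i=0 .
\end{equation}
For a long chain with generic parameters it suffices to check this on eigenvectors. There $\mathbf y_i(n)=g\,t^{-n}\Psi_i(u_0+n+\frac{\pi_i}2)$, with $\Psi$ of bounded degree by Proposition~\ref{prop:reg}. By continuity \eqref{eq:rec} holds for all parameters of the long chain. For any other chain, add sites $\theta'$ and send them to infinity, using the sources $P_i(u)\prod(1-u/\theta')$ in the definition of $\sigma$. This normalisation is allowed because constant factors in the sources are absorbed by rescaling the $\Psi_i$.

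\emph{Step 3.} Take a band with top components $\sigma_{i,a}t^{-\lfloor a\rfloor\omega_i}Q_i(u_0+a)$, and let $y_i(n)$ be its vectors divided by $\sigma$ as above. By Lemma~\ref{lem:band}, $y$ is a $G(K)$-translate of $\psi(\mathbf y)$. By \eqref{eq:rec}, $y_i(n)=\sum_\zeta\zeta^np_{i,\zeta}(n)$ with polynomials $p_{i,\zeta}$.

Let $\Theta$ multiply the term with exponential $\zeta^n$ by $\zeta$. This is a ring automorphism that commutes with $\mathsf S$ and fixes polynomials in $n$. It preserves the Pl\"ucker relations and the band relations written for $y$. So $\Theta y$ again defines a band, with the same top components as $t^{-1}y$. Hence $\Theta y=g^{-1}y$ with $g\in tN_-(K)$.

View $G(K)$ as an algebraic group over $\C$. Since $\Theta$ is diagonalisable, the unipotent part of $g$ fixes $y$, and is trivial by Lemma~\ref{lem:band}(b). So $g$ is conjugate to $t$ under $N_-(K)$, and we may assume $g=t$. Then $t^ny_i(n)=\sum_\zeta p_{i,\zeta}(n)$ is a polynomial in $n$, which we write as $\Psi_i(u_0+n+\frac{\pi_i}2)$. The Pl\"ucker relations and \eqref{eq:Q2} hold at infinitely many points, hence identically. This is the required system.

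If two complex systems have the same $T_i$, then $y'=gy$ for some $g\in G$. Applying $\Theta$ gives $t^{-1}gy=gt^{-1}y$, so $g\in G^t$ and $\Psi'=g\Psi$.
\end{proof}

\subsection{Dominant solutions}

\begin{lem}\label{lem:dom}
Let $\Psi$ be a complex polynomial Q-system of $\fl$-dominant weight $\mu$.
\begin{itemize}
\item[(a)] If $g\in G^t$ and $g\Psi$ has $\fl$-dominant weight, then $g\in B_-$.
\item[(b)] The TQ-formula, as a map on monic polynomials of degrees $M_i$, has injective differential at the top components of $\Psi$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The group $B_-$ only rescales top components. By the Bruhat decomposition we may therefore assume $g=\dot w^{-1}$, with $w$ in the Weyl group of $\fl$.

For any $w\in W$, define $\nu_w$ by $\deg Q_{w\omega_i}=(\lambda,\omega_i)-(\nu_w,w\omega_i)$. Let $\rho_w$ be half the sum of the roots $\beta$ of $\fl$ with $w^{-1}\beta>0$. We claim that $\nu_w=\mu+\rho_1-\rho_w$. Pass from $w$ to $ws_i$, with $\beta=w\alpha_i>0$, and compare degrees in \eqref{eq:QQ}. If $t^\beta\ne1$, then $\nu_{ws_i}=\nu_w$.

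If $t^\beta=1$, then $(\nu_w,\beta)=(\mu+\rho_1,\beta)-1\ge0$. The right side of \eqref{eq:QQ} has degree $2\deg Q_\gamma+(\nu_w,\beta)$, which excludes $\deg Q_{\gamma'}=\deg Q_\gamma$. So the left side has degree $\deg Q_\gamma+\deg Q_{\gamma'}-1$, and $\nu_{ws_i}=\nu_w+\beta$. This proves the claim. The weight of $g\Psi$ is thus $w^{-1}(\mu+\rho_1)-\rho_1$, which is $\fl$-dominant only for $w=1$.

(b) Let $\delta Q$ lie in the kernel. By Lemma~\ref{lem:band} over the dual numbers, there is $X\in\g$ such that $\delta Q_i$ is the top component of $(\Ad(t^n)X)\Psi_i$ at $u=u_0+n+\frac{\pi_i}2$. Since $\delta Q_i$ is a polynomial, we may replace $X$ by its component in $\fl$. Dropping the part of $X$ in the Lie algebra of $B_-$ changes $\delta Q_i$ by a multiple of $Q_i$. It therefore suffices to exclude the following: $X\neq0$ is a sum of positive root vectors of $\fl$, and the Cartan part of $\Ad(b(u)^{-1})X$ is bounded as $u\to\infty$.

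Work in the adjoint group and put $\tilde b=b\,u^{-\lambda}$. Its torus part grows like $u^{-\mu}$. By \eqref{eq:miura}, $\tilde b(u+1)=t\,\tilde b(u)\tilde m(u)$, where $\tilde m$ has a limit in $t^{-1}N_-$. This limit lies in the $B_+$ double coset of a Coxeter element, so it is regular \cite[\S8]{St}.

Factor $\tilde b=b'e^{y}$, with $b'\in B_-\cap G^t$ and $y$ in the sum of the negative root spaces outside $\fl$. Then
\[
 m'(u):=b'(u)^{-1}b'(u+1)=t\,e^{y(u)}\tilde m(u)e^{-y(u+1)}\in G^t .
\]
By induction on height, $t^{-\alpha}y_\alpha(u)-(1+O(1/u))\,y_\alpha(u+1)$ is bounded for each coordinate $y_\alpha$. As $t^\alpha\neq1$, $y$ is bounded. So $m'(\infty)$ exists and is unipotent, and $t^{-1}m'(\infty)$ is regular in $G$. Hence $m'(\infty)$ is a regular unipotent element of $G^t$.

Put $Z=\Ad(b')^{-1}X\in\fl$, so that $Z(u)=\Ad(m'(u))Z(u+1)$. Let $Z_k$ be its part of height $k$ in $\fl$, and let $d=\max_{k\ge1}(\deg Z_k+k)$. A root $\beta$ of maximal height occurring in $X$ contributes degree $(\mu,\beta)\ge0$, so $d\ge1$. Our assumption and the boundedness of $y$ give $\deg Z_0\le d-1$.

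Take the least $k\ge1$ attaining the maximum, so that $\deg Z_{k-1}\le d-k$. Let $f$ be the part of height $-1$ of $\log m'(\infty)$. In height $k-1$ the difference equation for $Z$ reads $[f,Z_k]=O(u^{d-k-1})$. But $f$ is principal in $\fl$, so $\ad f$ is injective in positive height. This contradicts $\deg Z_k=d-k$.
\end{proof}

\subsection{Removing the twist}\label{sec:untwist}
We use the following result of Ilin and Rybnikov \cite[Theorem A]{IR}. For the filtration with $\operatorname{gr}Y(\g)=U(\g[s])$,
\begin{equation}\label{eq:IR}
 \operatorname{gr}\cB(t)=\cA_\fl ,
\end{equation}
where $\cA_\fl\subset U(\fl[s])$ is the universal Gaudin algebra. In degree zero this shows that $\cB(t)$ contains the centre of $U(\fl)$. So a joint eigenvalue $T$ occurs in multiplets of only one highest weight $\mu$, and its generalised eigenspace $E\subset H_\mu$ lies in $H_\mu^\sing$.

For $t'$ near $t$, the space $E$ deforms holomorphically to a spectral subspace $E(t')\subset H_\mu$. Take any regular $t'\to t$ and any joint eigenvalues of the $\bQ_i$ on $E(t')$. After rescaling, a subsequence converges to nonzero polynomials $Q_i$ of degrees at most $M_i$, and these give $T$ through the TQ-formula. By Lemma~\ref{lem:ext} they extend to a polynomial Q-system, of weight $\mu'\ge\mu$. By Proposition~\ref{prop:compl}, $T$ occurs at a weight $\nu\ge\mu'$. Since $\nu\le\mu$, we get $\mu'=\mu$. Together with Proposition~\ref{prop:compl} and Lemmas~\ref{lem:ext} and~\ref{lem:dom}(a), this proves Theorem~\ref{thm:1}(a).

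It also shows that the whole joint spectrum of the $\bQ_i$ on $E(t')$ converges to one monic tuple $Q$. By Lemma~\ref{lem:dom}(b), near $(t,Q)$ the coefficients of the polynomials are holomorphic functions of the twist and of finitely many coefficients of the $T_i$. By holomorphic functional calculus, the same functions express the $\bQ_i$ through the $\bT_i$ on $E(t')$.

So the $\bQ_i$ have limits on $E$ as $t'\to t$. The limits lie in $\cB_\mu[u]$ and satisfy the TQ-formula, and therefore their coefficients generate $\cB_\mu$. With Lemma~\ref{lem:ext} this proves the first half of Theorem~\ref{thm:2}.

\section{Non-degeneracy and faithfulness}\label{sec:nondeg}

\subsection{The Gaudin algebra at level one}
Let $S_1,\dots,S_r$ be homogeneous generators of the centre of the affine vertex algebra at the critical level $-h$. Let $S_{i,n}$ now denote the mode that lowers the degree by $n$. Dropping all normally ordered terms that contain negative modes of $\widehat\g$ gives $\hat S_{i,n}\in U(\g[s])$, which vanishes for $n<0$. These elements generate $\cA_\g$.\footnote{The opposite ordering convention gives the same algebra. The centre is the centraliser of its quadratic element in $U(s^{-1}\g[s^{-1}])$ \cite{Ry1}, and so is stable under the antipode.}

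\begin{prop}\label{prop:one}
Let $\LL$ be an irreducible integrable $\widehat\g$-module of level one, and $\LL_\mu^\sing$ its space of $\g$-highest vectors of weight $\mu$. The vectors of $\LL_\mu^\sing$ killed by all $\hat S_{i,n}$ with $n>0$ span at most a line.
\end{prop}

The proof uses the coset near the critical level, as in \cite{ACL}. Hamiltonian vector fields on opers play a related role in \cite{FG}.

\begin{proof}
Assume $\LL_\mu^\sing\neq0$. Let $m_n$ be the number of roots $\alpha>0$ with $(\mu+\rho,\alpha)=n$. No two of them differ by a root, so they are linearly independent and $m_n\le r$. A nonzero weight space $\LL_\nu$ has character $q^{(\nu,\nu)/2}\prod_n(1-q^n)^{-r}$, up to a common shift \cite{Kac}. By the Weyl denominator formula, the character of $\LL^\sing_\mu$ is a power of $q$ times
\begin{equation}\label{eq:hilb}
 \prod_{n\ge1}(1-q^n)^{-(r-m_n)} .
\end{equation}
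Let $\xi$ be the covector of lowest degree on $\LL_\mu^\sing$. It suffices to show that $\xi\cA_\g$ is the whole graded dual.

\emph{Raising operators.} Let $\mathbb V$ be the vacuum module of level $-h-1+\epsilon$ over $\C[[\epsilon]]$, and $\LL_0$ the basic level one module. At $\epsilon=0$, a singular vector of weight $\nu$ in $\mathbb V$ has degree $-(\nu,\nu+2\rho)/2\le0$. So $\mathbb V$ is irreducible there, and its contravariant form is invertible over $\C[[\epsilon]]$. Thus $\mathbb V$ is the graded dual of $U(s\g[s])$ as a $\g[s]$-module. Projection to its vacuum then identifies $(\LL_0\otimes\mathbb V)^{\g[s]}$ with $\LL_0^\g[[\epsilon]]$, compatibly with setting $\epsilon=0$.

Lift $S_i$ to a vector $S_i^\epsilon$ of the diagonal affine vertex subalgebra of $\LL_0\otimes\mathbb V$, which has level $-h+\epsilon$. By the above there is a homogeneous $\g[s]$-invariant vector $C_i=S_i^\epsilon+\epsilon X_i$. Its modes act on $\LL\otimes\mathbb V$ and commute with the diagonal $\widehat\g$. Hence
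\[
 [C_{i,k},C_{j,l}]=\epsilon[C_{i,k},X_{j,l}],\qquad [S^\epsilon_{i,k},S^\epsilon_{j,l}]=-\epsilon[S^\epsilon_{i,k},X_{j,l}].
\]
So $\epsilon^{-1}[C_{i,k},C_{j,l}]$ reduces to $-\{S_{i,k},S_{j,l}\}$, for the Poisson bracket on the centre defined by varying the level.

The modes $C_{i,n}$ act on the coinvariants of $\LL\otimes\mathbb V$ under $s^{-1}\g[s^{-1}]$, which are $\LL[[\epsilon]]$. At $\epsilon=0$ they act there as $\hat S_{i,n}$. For $n>0$ we can therefore define $D_{i,n}=\epsilon^{-1}C_{i,-n}|_{\epsilon=0}$. This operator on $\LL$ commutes with $\g$, raises the degree by $n$, and satisfies
\begin{equation}\label{eq:D}
 [D_{i,n},\hat S_{j,l}]=-\{S_{i,-n},S_{j,l}\}\big|_{S\to\hat S}\ \in\cA_\g .
\end{equation}
For $l=n$ the right side has degree zero. On $\LL^\sing_\mu$ it gives an $r\times r$ matrix of scalars $c_n$.

\emph{The rank of $c_n$.} We use the Feigin--Frenkel theorem in the following form \cite[Chapters 4 and 8]{Fre}. The centre is the Poisson algebra of functions on opers on the punctured disc. The Miura map sends a Cartan-valued series $b(s)=\sum b_ns^{-n}$ to the oper $s\partial_s+f+b(s)$, where $f=\sum f_i$. It is Poisson for a constant bracket that pairs $b_n$ with $b_{-n}$, nondegenerately for $n\neq0$. The central character at which $c_n$ is evaluated is the image of the constant series $b_0=-\mu-\rho$.

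Thus $c_n$ is the product of a nondegenerate pairing with the differentials of the Miura map in the modes $n$ and $-n$. An element in the kernel of such a differential is an infinitesimal gauge transformation. It has the form $(\pm n+\ad(b_0+f))y$, with $y$ a sum of positive root vectors, and lies in the Cartan subalgebra. On $\g/\operatorname{Lie}B_-$ this operator is triangular, with eigenvalues $\pm n-(\mu+\rho,\alpha)$. So one differential is invertible and the other has kernel of dimension at most $m_n$. Hence $\operatorname{rank}c_n\ge r-m_n$.

\emph{Counting.} Since $\xi D_{i,n}=0$, the commutators \eqref{eq:D} define derivations of the connected graded algebra $\cA_\g/\operatorname{Ann}\xi$. For each $n$ choose $r-m_n$ linear combinations of the $\hat S_{j,n}$ and as many of the $D_{i,n}$, dual to each other under $c_n$. Modulo the augmentation ideal, the resulting derivations are dual to the chosen elements.

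These elements are then algebraically independent. Indeed, if a relation had lowest order $p$, applying $p$ derivations and reducing modulo the augmentation ideal would show that its terms of order $p$ vanish. So the character of $\xi\cA_\g$ is at least \eqref{eq:hilb}.
\end{proof}

\subsection{Non-degeneracy}
We prove Theorem~\ref{thm:1}(b). Filter the cyclic module $H$ by applying the filtration of $Y(\g)$ to its highest vector. Then $\operatorname{gr}H$ is a quotient of the local Weyl module of $\g[s]$ with highest weight $\lambda$. The two have the same dimension \cite{FoL,KN}, so they coincide. In simply laced type this Weyl module is a level one Demazure module \cite{FoL}. So $\operatorname{gr}H$ embeds in some $\LL$.

By the lattice construction \cite{Kac}, $\LL$ decomposes under $\widehat\fl$ according to the cosets of the root lattice of $\fl$. The weight $\mu$ occurs in only one summand. That summand is a tensor product of level one modules for the simple factors of $\fl$ and a Fock module for its centre. Likewise, $\cA_\fl$ is generated by the Gaudin algebras of the simple factors and the currents of the centre. By Proposition~\ref{prop:one}, at most a line of $\fl$-highest vectors of weight $\mu$ is killed by the positive degree part of $\cA_\fl$.

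By \eqref{eq:IR}, this part kills the associated graded of any joint eigenspace in $H^\sing_\mu$. So these eigenspaces are lines. The dual of $H_\mu^\sing$ is then a cyclic module over the commutative algebra $\cB_\mu$, hence its regular module. The remaining assertions follow.

\subsection{Faithfulness}
We finish the proof of Theorem~\ref{thm:2}. Let $H$ be irreducible, and take a system over $K$ with monic $Q_i$ of degrees $M_i$. It is primitive. By Theorem~\ref{thm:1}(a), its reduction has a generalised eigenspace $E\subset H_\mu^\sing$. Let $\Pi$ be a polynomial in finitely many values of the $T_i$ at generic points, such that $\Pi(\bT)=0$ on $E$. We show that $\Pi(T)=0$ in $K$.

By Theorem~\ref{thm:1}(b), there are a covector $\xi$ and polynomials $\Pi_j$ in such values for which the $\xi\Pi_j(\bT)$ form a basis of $E^*$. Pass to the long chain $H\otimes H'$ of Lemma~\ref{lem:approx}, and to the weight space $\sum M_i\alpha_i$ below its highest weight. When the added sites $\theta'$ are at infinity, the generalised eigenspace there is $E$ times the highest vector of $H'$. For nearby values of $(\theta,1/\theta')$ it deforms to a spectral subspace, on which the $\xi\Pi_j(\bT)$ remain a basis of the dual. On this subspace
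\[
 \Pi(\bT)=\sum_jc_j\,\Pi_j(\bT),
\]
where the $c_j$ are holomorphic in $(\theta,1/\theta')$ and vanish at the initial point.

By Lemma~\ref{lem:N}, the identity $\Pi(T)=\sum c_j\Pi_j(T)$ holds at all complex points $(t,P',Q')$ of $\cN$ close to the limit, for every compatible ordering of the roots of $P'$. Averaging over these orderings makes the $c_j$ holomorphic functions of the $P_i'$, taken up to scale, near $P_i$. The slice of $\cN$ at $t$ is smooth, so the identity also holds at the $K$-points of Lemma~\ref{lem:approx}. In the limit we get $\Pi(T)=0$.

Hence $\bT_i\mapsto T_i$ defines a homomorphism $\psi:\cB_\mu\to K$. The tuples $\psi(\bQ_i)$ and $Q_i$ have the same reduction and the same $T_i$, so they agree by Lemma~\ref{lem:dom}(b). The homomorphism is unique because the $\bQ_i$ generate $\cB_\mu$.

\subsection{Simple spectrum}
As in \cite{MTV1,FFR}, Theorem~\ref{thm:1}(c) follows from non-degeneracy and hermiticity. Let $x\mapsto x^*$ be the compact antilinear anti-involution of $\g$. In Drinfeld's presentation, $J(x)^*=-J(x^*)$ extends it to $Y(\g)$, compatibly with the coproduct. It reverses real spectral shifts. By uniqueness of the universal R-matrix, it therefore sends the coefficients of $R(u)$ to those of $R(-u)^{-1}$.

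For unitary $t$, the adjoint of a trace of $tR$ is thus a trace of $t^{-1}R^{-1}$ over some finite-dimensional module. This equals the trace of $tR$ over a dual module. So $\cB(t)$ is closed under $*$.

On a minuscule $V_i(\theta)$ one has $J(x)=(\theta+\frac h4-\frac12)x$. A common shift of the $\theta_n$ does not change the image of $\cB(t)$, and makes all these coefficients imaginary. Then $*$ is the adjoint for the standard positive scalar product on $H$, so $\cB(t)$ is diagonalisable. Since $H$ is irreducible, (c) follows from (a) and (b).

\section{Oscillator Q-operators for $\so(2r)$ invariant spin chains}\label{sec:osc}

Let $\g=\so(2r)$ with $r\ge4$, let all sites carry the vector representation, and let $t$ be regular. We adopt the notation of \cite{Fr}. The basis vector with index $\pm a$ has weight $\pm\varepsilon_a$, the index $-r$ is highest, $t^{\varepsilon_a}=e^{\phi_a}$ and $\kappa=r-1$. Let $\bQ_s(x;\vec\alpha)$, $\bQ_f(x;a)$ and $\bar\bQ_f(x;a)$ be the oscillator traces of \cite[\S6]{Fr}, with $a=r$ denoting the basic ones. We evaluate the $n$th Lax matrix at $x-\theta_n$, order the sites to match our monodromy, and normalise the twisted trace of $1$ to be $1$.

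\begin{prop}\label{prop:osc}
The oscillator traces are the Q-operators of Proposition~\ref{prop:reg}:
\[
 \bQ_{\frac12\sum\alpha_a\varepsilon_a}(u)=\bQ_s(u-\tfrac\kappa2;\vec\alpha),\qquad
 \bQ_{\varepsilon_a}(u)=\bQ_f(u-\hf;a),\qquad \bQ_{-\varepsilon_a}(u)=\bar\bQ_f(u-\hf;a).
\]
Here $\alpha_a=\pm1$ are the entries of $\vec\alpha$.
\end{prop}

On a weight space, the highest power of $x$ in each trace comes only from the leading diagonal entries of the Lax matrices, so the traces are monic. The traces at the same node are related as in \eqref{eq:weyl}, and the diagram automorphism exchanges the spinor nodes. It therefore suffices to treat one operator of each type.

\subsection{Spinor type}
Taking traces in the factorisation formula of \cite[\S5.1]{Fr} shows that the transfer matrix of the Lax matrix $\mathcal L_s(x)$ on Fock space is a scalar function of the twist times
\[
 \bQ_s(x+s;+,\dots,+)\;\bQ_s(x-s-\kappa;-,\dots,-);
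\]
see \cite{FKT}. For $2s=k$ the vacuum is a highest vector, with diagonal entries $x+s$ and $x-s$. So the top irreducible subquotient is $W_k$ for the node $r$ \cite{AMR}, and on it $\mathcal L_s(x)=(x+s)\bar R_{W_k,V_1}(u)$ with $x+s=u+\frac r2$. For $k=1$ this shift is fixed by the pole at $u=-r/2$, which comes from the factor $Y_{1,r/2}^{-1}$ in $\chi(V_r)$ as in Section~\ref{sec:poly}. For larger $k$ it follows because the vacuum entries are multiplicative under fusion.

In any fixed depth, the Fock space and $W_k$ have the same character for large $k$. So \eqref{eq:KR} gives, to any order in $z$ and for large $k$,
\[
 \bQ_s(u+\tfrac r2;+,\dots,+)\,\bQ_s(v-\tfrac\kappa2;-,\dots,-)\equiv\tilde{\mathbf F}(u)\,\bQ_r(v),\qquad v=u-k+\hf,
\]
with $\tilde{\mathbf F}$ invertible and independent of $k$. Both sides are polynomial in $k$, so $v$ may be treated as an independent variable. The two factors depending on $v$ are monic, hence equal.

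\subsection{First fundamental type}
The same argument applies to the Lax matrix $\mathfrak L_k(x)$ of \cite[\S5.3]{Fr}. Its transfer matrix is proportional to $\bQ_f(x-x_1;r)\bar\bQ_f(x-x_2;r)$, with $x_2-x_1=k+\kappa$. Put $x-x_1=u+\kappa$. The first two vacuum entries are then $(u+\kappa)(u+1)$ and $(u+\kappa)(u-k+1)$. On the top subquotient, $\mathfrak L_k=(u+\kappa)(u+1)\bar R_{W_k,V_1}(u)$ for the node $1$, with the shift fixed by \eqref{eq:sl2}. Comparison with \eqref{eq:KR} gives $\bQ_1(v)=\bar\bQ_f(v-\hf;r)$. This proves Proposition~\ref{prop:osc}.

\subsection{QQ-relations for $D_r$}
By Propositions~\ref{prop:reg} and~\ref{prop:osc}, the oscillator traces commute with each other and belong to a full operatorial QQ-system, for all $r$ and $N$. Label $\vec\alpha$ by the positions of its minus signs and put $\theta_n=0$. Then \eqref{eq:QQ} includes
\begin{align*}
 e^{\phi_1}\bQ_s(x-1;\{2\})\bQ_s(x;\{1\})-e^{\phi_2}\bQ_s(x;\{2\})\bQ_s(x-1;\{1\})&=(e^{\phi_1}-e^{\phi_2})\mathbf A(x),\\
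 e^{\phi_1}\bQ_s(x-1;\emptyset)\bQ_s(x;\{1,2\})-e^{-\phi_2}\bQ_s(x;\emptyset)\bQ_s(x-1;\{1,2\})&=(e^{\phi_1}-e^{-\phi_2})\mathbf A(x),\\
 e^{\phi_{r-1}}\bQ_f(x+1;r)\bQ_f(x;r-1)-e^{\phi_r}\bQ_f(x;r)\bQ_f(x+1;r-1)&=(e^{\phi_{r-1}}-e^{\phi_r})\mathbf A'(x),
\end{align*}
where
\[
 \mathbf A(x)=\bQ_{\varepsilon_3+\dots+\varepsilon_r}(x+\tfrac r2-1),\qquad \mathbf A'(x)=(x+1)^N\bQ_{\varepsilon_{r-1}+\varepsilon_r}(x+1).
\]
For $r=4$ these are the three relations tested in \cite[\S6.3]{Fr}, and $\mathbf A$ is a Q-operator of the middle node, as expected there.

\section{Conclusion}\label{sec:conc}

We have identified the spectrum of simply laced rational chains with the polynomial solutions of the extended Q-system, with no genericity assumption on the twist, the inhomogeneities or the Bethe roots. For irreducible chains this identification is an isomorphism of algebras.

Several questions remain. For reducible $H$ we have the bijection of Theorem~\ref{thm:1}(a), but we have not shown that \eqref{eq:Q1} and \eqref{eq:Q2} give the correct multiplicity at a non-primitive solution. The conjecture of \cite{EV} is phrased through a smaller set of equations for pure spinors, supplemented by kinematic constraints. We have used the full system and have not compared the two ideals. Theorem~\ref{thm:1}(c) would extend to non-minuscule sites given a positive invariant scalar product on them. The Q-operators of the inner nodes were obtained without explicit oscillator Lax matrices. Finally, the level one argument relies on $\g$ being simply laced, so $\so(2r+1)$ and $\mathfrak{sp}(2r)$ need a further idea.

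\appendix
\section{Composition factors}\label{app}

We derive (C4). The module $H$ has the character of Nakajima's standard module with highest monomial $m=\prod Y_{i,a}^{w_{i,a}}$. By \cite[\S\S13--14, in particular Theorem 14.3.2]{N1}, a monomial $m_v=m\prod A_{i,a}^{-v_{i,a}}$ occurs in this character exactly when the graded quiver variety $\mathfrak M(v,w)$ is nonempty. If it occurs and is dominant, it is the highest monomial of a composition factor.

A point of $\mathfrak M(v,w)$ is represented by a graded framed quiver representation on spaces $\mathsf V_{i,a},\mathsf W_{i,a}$ of dimensions $v_{i,a},w_{i,a}$, such that every sequence
\[
 \mathsf V_{i,a+1/2}\longrightarrow\mathsf W_{i,a}\oplus\bigoplus_{j\sim i}\mathsf V_{j,a}\longrightarrow\mathsf V_{i,a-1/2}
\]
is a complex with injective first map. The exponent of $Y_{i,a}$ in $m_v$ is the dimension of the middle term minus those of the outer terms.

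Let $m_{v'}$ be dominant. Starting from $v=0$, suppose that we have a point of $\mathfrak M(v,w)$ with $v\le v'$ and $v\ne v'$. Choose $(i,a)$ with $v_{i,a+1/2}<v'_{i,a+1/2}$ and $\operatorname{Re}a$ minimal. The exponent of $Y_{i,a}$ in $m_v=m_{v'}\prod A_{j,b}^{v'_{j,b}-v_{j,b}}$ is then positive. So the complex has nonzero middle cohomology. Adjoin to $\mathsf V_{i,a+1/2}$ a vector mapping to a cycle that is not a boundary. All relations and all injectivity conditions are preserved. By induction $\mathfrak M(v',w)$ is nonempty, which proves (C4).

\end{document}
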